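\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\pv}{\operatorname{p.v.}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Tail}{Tail}
\DeclareMathOperator*{\osc}{osc}

\title{Gradient regularity in the obstacle problem\\ for the fractional $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that solutions to the obstacle problem for the fractional $p$-Laplacian inherit Lipschitz, $C^1$ and $C^{1,\alpha}$ regularity from the obstacle whenever $1<p<2/(1-s)$. The estimates hold at every interior point, including the free boundary points where the gradient vanishes and the equation degenerates or becomes singular. The range is sharp: for $p\ge 2/(1-s)$, $C^{1,\alpha}$ regularity fails even for the zero obstacle. We also show that for $p>2$ a solution can be less regular at a critical point than the linearized problem predicts.
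\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the obstacle problem
\begin{equation}\label{problem}
\min\{\cL u-f,\ u-h\}=0
\end{equation}
for the operator
\begin{equation}\label{operator}
\cL u(x)=\pv\int_{\R^n}|u(x)-u(y)|^{p-2}\big(u(x)-u(y)\big)K(x-y)\dd y,\qquad s\in(0,1),\quad p>1 .
\end{equation}
The model case is $K(z)=|z|^{-n-sp}$, for which $\cL$ is the fractional $p$-Laplacian; the precise assumptions are in Section~\ref{sec_prelim}.

For $p=2$ the theory is well developed. Silvestre \cite{Sil} proved that solutions are $C^{1,\alpha}$, Caffarelli, Salsa and Silvestre \cite{CSS} obtained the optimal $C^{1,s}$ estimate, and general kernels were treated in \cite{CRS,RW}. For the local $p$-Laplacian, solutions are again $C^{1,\alpha}$ (see \cite{CL}), and their growth at the free boundary is known \cite{ALS}.

The problem that is both nonlocal and nonlinear was set up by Korvenp\"a\"a, Kuusi and Palatucci \cite{KKP}. They proved existence and uniqueness, and showed that boundedness, continuity and H\"older continuity pass from the obstacle to the solution. They also asked whether higher regularity holds as in the linear case, and with which exponent. The linear proofs start from semiconvexity, which is obtained by averaging translates of a supersolution. This is not available when $p\neq2$.

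There has since been much progress on the equation without obstacle. Explicit H\"older exponents were found in \cite{BLS} and Lipschitz estimates in \cite{BT,BS}. Giovagnoli, Jesus and Silvestre \cite{GJS} proved that fractional $p$-harmonic functions are $C^{1,\alpha}$ for $2\le p<2/(1-s)$, and Zhang \cite{Zh} did so for $1<p<2$ and $sp>p-1$; see \cite{LZ} for equations with a right-hand side. In the presence of an obstacle, the closest work we know is that of Jesus, Sobral and Urbano \cite{JSU}, on Lipschitz regularity for the parabolic problem. To our knowledge, continuity of the gradient across the whole free boundary has been open for every $p\ne2$.

We settle this question. The relevant parameter is
\begin{equation}\label{kappa}
\kappa:=2-p(1-s),
\end{equation}
the order of the linearization of $\cL$ at a nonconstant affine function. Our results are the following.

\smallskip\noindent
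-- Let $1<p<2/(1-s)$, that is, $\kappa>0$. If the obstacle is Lipschitz, so is the solution (Theorem~\ref{thm:lip}). If the obstacle is $C^1$, so is the solution, and if it is $C^{1,\alpha}$ with $\alpha\le\alpha_0$, so is the solution (Theorem~\ref{thm:main}). Here $\alpha_0>0$ is a structural constant, and no lower bound on $|\nabla h|$ is required.

\smallskip\noindent
-- Let $p\ge2/(1-s)$. Then there is a solution with $h\equiv f\equiv0$ which is not $C^{1,\alpha}$ for any $\alpha>0$, and which is not even differentiable if $p>2/(1-s)$ (Theorem~\ref{thm:range}).

\smallskip\noindent
-- The linear theory for operators of order $\kappa$ suggests $C^{1,\kappa/2}$ regularity. For every $2<p<2/(1-s)$ this fails at critical points: there is a solution with $h\equiv0$ and $f\in C^1$ that grows like $(x_1)_+^{1+\beta_*}$, with $\beta_*<\kappa/2$ (Theorem~\ref{thm:drop}). For $p>3$ it fails with $f\equiv0$ as well.

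\smallskip
The proofs do not use the interior estimates quoted above. Taking for $h$ a very negative constant, Theorem~\ref{thm:main} gives $C^{1,\alpha}$ regularity of fractional $p$-harmonic functions for all $1<p<2/(1-s)$.

We use the doubling of variables of Ishii and Lions \cite{IL}, which was adapted to nonlocal equations in \cite{BCI} and to the fractional $p$-Laplacian in \cite{BT}. Estimates that are uniform in an added slope go back to \cite{IS}. The alternative between a smaller gradient bound and closeness to an affine function is central in \cite{GJS}. Two further ingredients are needed here.

First, we absorb the localization errors by deforming the integration variable, in the spirit of the variable-radius convolutions of Caffarelli \cite{Caf} and of the couplings in \cite{GMS}. The errors then fall on the kernel rather than on the nonlinearity, and they are linear in the small parameter even for $p<2$.

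Second, this argument gives no information at two slopes: zero, where the equation degenerates, and the slope of the obstacle, where there is no equation. We show that these two exceptions force the gradient of any nonaffine limit to take values in the segment joining them. The limit is therefore one-dimensional, and it is excluded by a Liouville theorem.

We do not determine the optimal value of $\alpha_0$. For $p>2$, Theorem~\ref{thm:drop} bounds it by a root of a transcendental equation, and it would be interesting to know whether this root gives the sharp growth at the free boundary. The structure of the free boundary at critical points is also left open.

The paper is organized as follows. Section~\ref{sec_prelim} fixes the notation, and Section~\ref{sec_coupling} contains the basic estimate at a maximum point. Lipschitz regularity is proved in Section~\ref{sec_lip} and gradient regularity in Section~\ref{sec_grad}. The examples are in Section~\ref{sec_sharp}.

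\section{Preliminaries}\label{sec_prelim}

The kernel $K$ is even, locally Lipschitz in $\R^n\setminus\{0\}$, and satisfies
\begin{equation}\label{kernel}
\Lambda^{-1}\le K(z)|z|^{n+sp}\le\Lambda,\qquad |\nabla K(z)|\le\Lambda|z|^{-n-sp-1}.
\end{equation}
We write $J(t)=|t|^{p-2}t$ and $\Delta_zu(x)=u(x+z)-u(x)$. Note that $\kappa=sp-p+2<2$ and that $|z|^{p-2}K(z)\approx|z|^{-n-\kappa}$. The space $L^{p-1}_{sp}(\R^n)$ consists of the functions $u\in L^{p-1}_{\rm loc}(\R^n)$ for which
\[
\Tail(u;r):=\Big(r^{sp}\int_{\R^n\setminus B_r}|u|^{p-1}|x|^{-n-sp}\dd x\Big)^{1/(p-1)}
\]
is finite. Inequalities for $\cL u$ are understood in the weak sense, through
\[
\langle\cL u,\eta\rangle=\frac12\int_{\R^n}\int_{\R^n}J(\Delta_zu(x))\,\Delta_z\eta(x)\,K(z)\dd x\dd z .
\]

\begin{definition}
Let $h,f$ be continuous in an open set $\Omega$. A function $u\in W^{s,p}_{\rm loc}(\Omega)\cap L^{p-1}_{sp}(\R^n)\cap C(\Omega)$ is a \emph{solution to \eqref{problem} in $\Omega$} if $u\ge h$ and $\cL u\ge f$ in $\Omega$, and $\cL u=f$ in $\{u>h\}$.
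\end{definition}

For $f=0$ this covers the variational solutions of \cite[Sections 3 and 4]{KKP}. It is shown there that if $\Omega\Subset\Omega'$ are bounded and $g\in W^{s,p}(\Omega')\cap L^{p-1}_{sp}(\R^n)$, then the variational inequality over $\{v\in W^{s,p}(\Omega'):v\ge h\text{ in }\Omega,\ v=g\text{ outside }\Omega\}$ has a unique solution whenever this class is nonempty. For continuous $h$, that solution has all the properties listed above.

If $u$ is a solution with data $h,f,K$, then $u(x_0+rx)/(rm)$ is a solution with data
\begin{equation}\label{scaling}
h(x_0+rx)/(rm),\qquad r^{\kappa-1}m^{1-p}f(x_0+rx),\qquad r^{n+sp}K(rz),
\end{equation}
and the new kernel still satisfies \eqref{kernel}.

Until Section~\ref{sec_sharp} we assume that $\kappa>0$ and that $f\in C^\theta$, where
\begin{equation}\label{theta}
\max\{0,1-\kappa\}<\theta\le\min\{1,p-1\}.
\end{equation}
Such exponents exist because $p-1-(1-\kappa)=sp$. In particular every Lipschitz $f$ is allowed. We denote the $C^\theta$ seminorm by $[f]_\theta$, and we fix
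\begin{equation}\label{exponents}
\sigma=\min\{\kappa,sp\},\qquad\beta=\tfrac14\min\{\sigma,1,\theta+\kappa-1\},\qquad\zeta=\beta/p .
\end{equation}
The positive constants $C,c$ may depend on the \emph{data} $n,s,p,\Lambda,\theta$; further dependence is indicated.

We will use repeatedly that
\begin{equation}\label{J}
J(t')-J(t)\approx(t'-t)(|t|+|t'|)^{p-2}\qquad(t<t').
\end{equation}
In particular, for $E\ge0$ the difference $J(t+E)-J(t)$ is at most $CE(|t|+E)^{p-2}$ if $p\ge2$, and at most $CE^{p-1}$ if $p\le2$. Integrating \eqref{J} over the sphere gives
\begin{equation}\label{sphere}
\int_{\mathbb S^{n-1}}\big[J(\xi\cdot v+t)-J(\xi\cdot v-t)\big]\dd v\le C(A)\,t\,|\xi|^{p-2}\qquad\text{if }0\le t\le A|\xi| .
\end{equation}

The next lemma is the usual passage from weak to pointwise inequalities; see \cite{KKL} for $f=0$. It holds for all $p>1$ and $s\in(0,1)$.

\begin{lemma}\label{lem:pointwise}
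Let $u$ and $f$ be continuous near $x_0$, with $\cL u\le f$ there. Suppose that $\Delta_zu(x_0)\le\xi\cdot z+A|z|^2$ for small $z$, where $\xi\neq0$ or $p\ge2$. Then $\big[J(\Delta_zu(x_0))-J(\xi\cdot z)\mathbf 1_{B_1}(z)\big]K(z)$ is integrable, and
\[
\pv\int_{\R^n}J(\Delta_zu(x_0))K(z)\dd z\ge-f(x_0).
\]
The symmetric statement holds for supersolutions touched from below.
\end{lemma}

\begin{proof}
The positive part of the integrand is integrable, by \eqref{sphere} if $\xi\ne0$ and by \eqref{J} if $p\ge2$. So the integral is defined in $[-\infty,\infty)$. Suppose that it is less than $-f(x_0)$. Let $v_t(x_0+z)=u(x_0)+\xi\cdot z+(A+1)|z|^2-t$ for $|z|<r$, and $v_t=u$ elsewhere. If $r$ is small, then $\cL v_0(x_0)>f(x_0)$. By the same bounds, the principal value $\cL v_t(x)$ converges uniformly and is continuous for $(x,t)$ near $(x_0,0)$. Thus $\cL v_t\ge f+\eps$, pointwise and weakly, in a ball $B$ around $x_0$, for some $\eps>0$ and all small $t$. For small $t>0$ the function $\eta=(u-v_t)_+$ is nontrivial and compactly supported in $B$. The monotonicity of $J$ gives $0\le\langle\cL u-\cL v_t,\eta\rangle\le-\eps\int\eta$, a contradiction.
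\end{proof}

\section{The coupling estimate}\label{sec_coupling}

Fix $g_0\in C^2((0,\infty))$ such that $g_0(t)=t^{1+\beta}$ for $t\le1$, $g_0(t)=-10t$ for $t\ge2$, and $g_0(t)\le2t$ for all $t$. For $0<\delta\le\delta_0$ set
\[
\omega(t)=t-\delta g_0(t).
\]
We take $\delta_0$ so small that $\frac12\le\omega'\le2$ and $|\omega''(t)|\le1/t$. The function $\omega$ is concave on $[0,1]$. We will maximize
\begin{equation}\label{Phi}
\Phi(x,y)=u(x)-u(y)-\psi(x,y),\qquad\psi(x,y)=q\cdot(x-y)+m(x)\,\omega(|x-y|)+\chi(x),
\end{equation}
where $q\in\R^n$ and $m,\chi$ are $C^2$. At a maximum point $(\bar x,\bar y)$ with $\bar x\ne\bar y$ we always write
\begin{gather*}
d=|\bar x-\bar y|,\qquad e=(\bar x-\bar y)/d,\qquad\xi=q+m(\bar x)\omega'(d)e,\qquad S=|\xi|,\\
a(z)=\Delta_zu(\bar x),\qquad b(z)=\Delta_zu(\bar y).
\end{gather*}
We compare $a(z)$ with $b(Tz)$, for a suitable diffeomorphism $T$.

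\begin{lemma}\label{lem:coupling}
For every $\gamma\in(0,1)$ there are $\mu_0,C>0$, depending on $\gamma$ and the data, with the following property. Let $(\bar x,\bar y)$ maximize $\Phi$ over $B_{d/4}(\bar x)\times B_{d/4}(\bar y)$, and let $S\ge\gamma$. Let $u$ be continuous near both points, with $\cL u\le f$ near $\bar x$ and $\cL u\ge f$ near $\bar y$. Let $T(z)=z+k(z)$, where $k\in C^2(\R^n;\R^n)$, $k(0)=0$ and $|Dk|\le\mu_0$. Assume that, for some $\mu\le\mu_0$,
\begin{itemize}
\item[(i)] $\frac12\le m\le2$ and $d|Dm|+d^2|D^2m|+|D\chi|+d|D^2\chi|\le\mu$ in $B_{d/4}(\bar x)$;
\item[(ii)] $S(|Dk|+d|D^2k|)\le\mu$ in $B_{d/4}$, and $\psi(\bar x+z,\bar y+Tz)\le\psi(\bar x,\bar y)$ for small $z$;
\item[(iii)] $a\le b\circ T+E$ a.e., where $E\ge0$ vanishes in $B_{d/4}$.
\end{itemize}
Set $G=J(b\circ T+E)-J(a)\ge0$, and let $H(z)$ be the distance from $0$ to $[a(z),b(Tz)+E(z)]$. Then
\begin{equation}\label{coupling}
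\int GK\dd z+\delta S^{p-2}d^{1+\beta-\kappa}\mathbf 1_{\{d\le1/2\}}\le C\Big(|f(\bar x)-f(\bar y)|+\mu S^{p-2}d^{1-\kappa}+I_1+I_2\Big),
\end{equation}
where
\[
I_1=\int_{|z|>d/8}H^{p-1}\Big(\frac{|k|}{|z|}+|Dk|\Big)K\dd z,\qquad I_2=\int\big[J(b\circ T+E)-J(b\circ T)\big]K\dd z .
\]
\end{lemma}

\begin{proof}
Put $B=b\circ T$, $A=DT(0)$ and $\xi'=\nabla_x\psi(\bar x,\bar y)$. By (i), $|\xi'-\xi|\le C\mu\le\gamma/2$. Since $\nabla_y\psi(\bar x,\bar y)=-\xi$, the inequality for $\psi$ in (ii) gives $A^T\xi=\xi'$. Varying one point at a time in $\Phi$, we get
\[
a(z)\le\xi'\cdot z+C|z|^2/d,\qquad b(z)\ge\xi\cdot z-C|z|^2/d\qquad(|z|<d/4).
\]
By (ii), it follows that $B(z)\ge\xi'\cdot z-C|z|^2/d$ for $|z|\le d/8$. For such $z$, let $\ell_0(z)$ be the point of $[a(z),B(z)]$ closest to $\xi'\cdot z$. Then
\begin{equation}\label{closest}
|\ell_0(z)-\xi'\cdot z|\le C|z|^2/d\qquad(|z|\le d/8).
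\end{equation}
For $|z|>d/8$, let $\ell_0(z)$ be the point of $[a(z),B(z)+E(z)]$ closest to $0$, so that $|\ell_0|=H$.

\emph{Upper bound.} Lemma~\ref{lem:pointwise} applies at $\bar x$ and at $\bar y$. The set $T(B_\eps)$ differs from the symmetric set $A(B_\eps)$ by a set of measure $O(\eps^{n+1})$, whose distance from the origin is comparable to $\eps$. Hence $\int_{B_1\setminus T(B_\eps)}J(\xi\cdot z)K=O(\eps^{p-sp})$, and we may change variables in the principal value at $\bar y$. We obtain
\begin{equation}\label{twopoint}
\pv\int\big[J(B)\rho-J(a)\big]K\dd z\le f(\bar x)-f(\bar y),\qquad\rho(z):=\frac{K(Tz)\det DT(z)}{K(z)} .
\end{equation}
By \eqref{kernel}, $|\rho-1|\le C(|k|/|z|+|Dk|)\le\frac12$. Since
\[
J(B+E)\rho-J(a)=\rho\big[J(B+E)-J(\ell_0)\big]+\big[J(\ell_0)-J(a)\big]+(\rho-1)J(\ell_0),
\]
and both brackets are nonnegative, we have
\[
J(B)\rho-J(a)\ge\tfrac12G+(\rho-1)J(\ell_0)-2\big[J(B+E)-J(B)\big].
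\]
The integral of $|(\rho-1)J(\ell_0)|K$ over $|z|>d/8$ is at most $CI_1$. In $B_{d/8}$, the even function $\rho_0(z)=K(Az)\det A/K(z)$ satisfies $|\rho_0-1|\le C\mu/S$ and $|\rho-\rho_0|\le C\mu|z|/(Sd)$. As $J(\xi'\cdot z)$ is odd,
\[
\pv\int_{B_{d/8}}(\rho-1)J(\ell_0)K=\int_{B_{d/8}}(\rho-\rho_0)J(\ell_0)K+\int_{B_{d/8}}(\rho_0-1)\big[J(\ell_0)-J(\xi'\cdot z)\big]K .
\]
By \eqref{closest} and \eqref{sphere}, both terms are bounded in absolute value by $C\mu S^{p-2}d^{-1}\int_{B_d}|z|^pK\le C\mu S^{p-2}d^{1-\kappa}$. Thus \eqref{twopoint} bounds $\int GK$ by the right-hand side of \eqref{coupling}.

\emph{Lower bound.} Let $d\le\frac12$ and $D=B-a$. Fix a small $t>0$, depending on $\gamma$ and the data, and put $z_0=4td\,\xi'/|\xi'|$. By \eqref{closest}, $\ell_0\approx Sd$ in $B_{2td}(z_0)$. Since $\ell_0\in[a,B]$, this gives
\[
G\ge c\,(Sd)^{p-2}\min\{D,Sd\}\qquad\text{in }B_{2td}(z_0).
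\]
Take $z_1\in B_{td}(z_0)$ and $z_2=z_1+tde$. We compare $\Phi(\bar x,\bar y)$ with $\Phi(\bar x+z_1,\bar y+Tz_2)$ and with $\Phi(\bar x+z_2,\bar y+Tz_1)$. Using (i), (ii) and $|q|\le CS$, we find
\begin{align*}
D(z_1)+D(z_2)&\ge2\psi(\bar x,\bar y)-\psi(\bar x+z_1,\bar y+Tz_2)-\psi(\bar x+z_2,\bar y+Tz_1)\\
&\ge m(\bar x)\big[2\omega(d)-\omega((1-t)d)-\omega((1+t)d)\big]-C\mu d\ \ge\ c\,\delta d^{1+\beta}-C\mu d .
\end{align*}
Integration in $z_1$ yields $\int GK\ge S^{p-2}(c\,\delta d^{1+\beta-\kappa}-C\mu d^{1-\kappa})$. Together with the upper bound, this proves \eqref{coupling}.
\end{proof}

\section{Lipschitz regularity}\label{sec_lip}

\begin{theorem}\label{thm:lip}
Let $1<p<2/(1-s)$, and let $f\in C^\theta(B_2)$ with $\theta$ as in \eqref{theta}. Let $u\in L^\infty(B_2)$ solve \eqref{problem} in $B_2$ with a Lipschitz obstacle $h$. Then
\[
\|\nabla u\|_{L^\infty(B_1)}\le C\Big(\|u\|_{L^\infty(B_2)}+\Tail(u;2)+\|\nabla h\|_{L^\infty(B_2)}+[f]_\theta^{1/(p-1)}\Big),
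\]
where $C$ depends only on the data.
\end{theorem}

\begin{proof}
By homogeneity we may assume that the sum in parentheses is at most $1$. Fix $N\ge2$ with $N(p-1)\ge sp+1$. In \eqref{Phi} take $q=0$, $\chi=0$, $\delta=\delta_0$ and
\[
m(x)=M\big(1-\tfrac49|x|^2\big)^{-N}.
\]
It suffices to show that $\Phi\le0$ in $B_{3/2}\times\overline B_{7/4}$ when $M$ is large, depending on the data.

Suppose not. Since $u$ is uniformly continuous on $\overline B_{7/4}$ and $m\to\infty$ at $\partial B_{3/2}$, the function $\Phi$ attains a positive maximum at some $(\bar x,\bar y)$, and $\bar x\neq\bar y$. Put $\bar m=m(\bar x)$ and $\ell=c_0(\frac32-|\bar x|)$. We take the constant $c_0$ so small that, in $B_\ell(\bar x)$,
\[
|1-\bar m/m|\le\tfrac14,\qquad|D^im|\le C\bar m\,\ell^{-i}\quad(i=1,2).
\]
We have $\bar m\ge cM\ell^{-N}$ and $\bar md\le4$, so that
\begin{equation}\label{dsmall}
d\le C\ell^2/M .
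\end{equation}
Moreover $u(\bar x)>h(\bar x)$. Otherwise $u(\bar x)-u(\bar y)\le h(\bar x)-h(\bar y)\le d<\bar m\,\omega(d)$, whereas $\Phi(\bar x,\bar y)>0$. Hence $\cL u=f$ near $\bar x$.

Fix, here and in the next section, a function $\phi\in C_0^\infty(B_1)$ with $0\le\phi\le1$ and $\phi=1$ in $B_{1/2}$. Set $k(z)=t(z)\,de$, where
\[
t(z)=\phi(z/\ell)\,t_0(z)+1-\phi(z/\ell),\qquad t_0(z)=\frac{\omega(d)}{d\,\omega'(d)}\Big(1-\frac{\bar m}{m(\bar x+z)}\Big).
\]
For $|z|\le\ell$ we have $-1\le t_0\le t\le1$, and the concavity of $\omega$ gives
\[
\psi(\bar x+z,\bar y+Tz)=m(\bar x+z)\,\omega((1-t)d)\le m(\bar x+z)\big(\omega(d)-t_0d\,\omega'(d)\big)=\psi(\bar x,\bar y).
\]
Hence $a(z)\le b(Tz)$ for $|z|\le\ell$. For $|z|>\ell$ we have $\bar y+Tz=\bar x+z$, and so $b(Tz)-a(z)=u(\bar x)-u(\bar y)>0$. Also, $|k|\le Cd\min\{|z|/\ell,1\}$ and $|D^ik|\le Cd\,\ell^{-i}\mathbf 1_{B_\ell}$ for $i=1,2$.

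We can therefore apply Lemma~\ref{lem:coupling} to $u/\bar m$, with $\gamma=\frac12$, $\mu=Cd/\ell$ and $E=0$. For $|z|\le\ell$, maximality gives $a(z)\le C\bar m|z|$ and $b(Tz)\ge-C\bar m|z|$. Thus, before the division by $\bar m$, we have $H\le C\bar m|z|$ in $B_\ell$. Outside $B_\ell$ we use $H\le|a|$ and the normalization. The result is
\[
\bar m^{p-1}d^{1+\beta-\kappa}\le Cd^\theta+C\bar m^{p-1}\frac d\ell\Big(d^{1-\kappa}+\int_{d/8}^\ell r^{-\kappa}\dd r\Big)+Cd\,\ell^{-sp-1}.
\]
Since $r/\ell\le(r/\ell)^{2\beta}$ and $2\beta<\kappa$, the middle term is at most
\[
C\bar m^{p-1}d^{1-\kappa}(d/\ell)^{2\beta}\le CM^{-\beta}\bar m^{p-1}d^{1+\beta-\kappa},
\]
by \eqref{dsmall}. For large $M$ it is absorbed by the left-hand side. As $1+\beta-\kappa\le\theta\le1$, we are left with $\bar m^{p-1}\le C\ell^{-sp-1}$. This contradicts $\bar m\ge cM\ell^{-N}$ when $M$ is large.
\end{proof}

\section{Gradient regularity}\label{sec_grad}

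The following is our main result.

\begin{theorem}\label{thm:main}
Let $1<p<2/(1-s)$, and let $f\in C^\theta(B_2)$ with $\theta$ as in \eqref{theta}. Let $u\in L^\infty(B_2)$ solve \eqref{problem} in $B_2$. If $h\in C^1(\overline B_2)$, then $u\in C^1(B_{1/2})$. Moreover, there are $\alpha_0\in(0,1)$ and $C$, depending only on $n,s,p,\Lambda,\theta$, such that if $h\in C^{1,\alpha}(\overline B_2)$ with $0<\alpha\le\alpha_0$, then
\[
\|u\|_{C^{1,\alpha}(B_{1/2})}\le C\Big(\|u\|_{L^\infty(B_2)}+\Tail(u;2)+\|h\|_{C^{1,\alpha}(B_2)}+[f]_\theta^{1/(p-1)}\Big).
\]
\end{theorem}

In particular $\nabla u=\nabla h$ on the contact set, and for $h\in C^{1,\alpha}$ the solution leaves the obstacle at rate at most $|x-x_0|^{1+\alpha}$ at every free boundary point $x_0$. The theorem follows by iterating the next proposition, in which the slope $q$ is arbitrary.

\begin{proposition}\label{prop:decay}
There is $\eps\in(0,1)$, depending only on the data, with the following property. Let $u$ be bounded and Lipschitz in $\R^n$, and let it solve \eqref{problem} in $B_{1/\eps}$ with $h\in C^1$. Suppose that, for some $q\in\R^n$,
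\[
|\nabla u(x)-q|\le1+\eps|x|^\zeta\ \text{ a.e. in }\R^n,\qquad\osc_{B_{1/\eps}}\nabla h\le\eps,\qquad[f]_{\theta;B_{1/\eps}}\le\eps(1+|q|)^{p-2}.
\]
Then $|\nabla u-q'|\le\frac12$ a.e. in $B_1$, for some $q'\in\R^n$.
\end{proposition}

\subsection{Limits of normalized sequences}

We prove Proposition~\ref{prop:decay} by compactness. A \emph{normalized sequence} consists of bounded Lipschitz functions $u_j$ on $\R^n$, vectors $q_j$ and numbers $\eps_j\to0$, such that $u_j$ solves \eqref{problem} in $B_{1/\eps_j}$ with data $h_j,f_j,K_j$, and
\begin{equation}\label{normalized}
|\nabla u_j-q_j|\le N(1+\eps_j|x|^\zeta),\qquad\osc\nabla h_j\le\eps_j,\qquad[f_j]_\theta\le\eps_j(1+|q_j|)^{p-2}
\end{equation}
for a fixed $N$. We always pass to a subsequence along which the following hold.
\begin{itemize}
\item The functions $w_j=u_j-u_j(0)-q_j\cdot x$ converge locally uniformly to a Lipschitz function $W$, the \emph{limit} of the sequence. Also, $K_j\to K$ locally uniformly away from $0$.
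\item Either $q_j\to q\in\R^n$ (the \emph{bounded case}), or $|q_j|\to\infty$ and $q_j/|q_j|$ converges.
\item Either the contact sets $\{u_j=h_j\}$ leave every compact set, or there is a convergent sequence of contact points $x_j$ (the \emph{contact case}).
\end{itemize}
In the contact case $|\nabla h_j(x_j)-q_j|\le2N$ for large $j$. So we may also assume that $h_j-u_j(0)-q_j\cdot x$ converges in $C^1_{\rm loc}$ to an affine function that touches $W$ from below. We call its gradient $\pi$. Then $|\pi-\nu|\le\Lip(W-\nu\cdot x)$ for every $\nu\in\R^n$.

The next lemma says that $W$ is affine if an extremal slope is approached, unless that slope makes the equation degenerate or belongs to the obstacle.

\begin{lemma}\label{lem:extremal}
Consider a normalized sequence, and let $\nu\in\R^n$ and $M>0$ satisfy
\[
\Lip(W-\nu\cdot x)\le M\le\limsup_{j\to\infty}\|\nabla w_j-\nu\|_{L^\infty(B_1)} .
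\]
In the bounded case assume $|q+\nu|\neq M$, and in the contact case assume $|\pi-\nu|<M$. Then $W$ is affine and $|\nabla W-\nu|=M$.
\end{lemma}

\begin{proof}
Replacing $q_j$ by $q_j+\nu$ and dividing by $M$, we may take $\nu=0$ and $M=1$. There is $\gamma\in(0,1)$ with $\big||q_j|-1\big|\ge2\gamma$ for large $j$. We choose $\delta$ small, then $R$ large, then $j$ large. Constants may depend on $N$, on $\gamma$ and, in the bounded case, on $q$, but not on $\delta,R,j$.

\emph{Step 1: the maximum point.} Fix a smooth $g_1$ with $0\le g_1\le10$, $g_1=0$ in $B_1$ and $g_1=10$ outside $B_2$. Consider \eqref{Phi} for $u=u_j$ and $q=q_j$, with
\[
m=1-\delta+\delta g_1,\qquad\chi(x)=(|x|/R-1)_+^4 .
\]
We have $m(x)\omega(t)\ge(1-3\delta)t$ for all $x,t$, and
\begin{equation}\label{confine}
m(x)\,\omega(t)\ge(1+\delta)t\qquad\text{if }|x|\ge2\text{ or }t\ge2 .
\end{equation}
For infinitely many $j$ we have $\|\nabla w_j\|_{L^\infty(B_1)}>1-\delta$, and we consider only those. Then $\Phi$ has a positive maximum over $\overline B_{5R}\times\overline B_{5R}$, at a point $(\bar x,\bar y)$ with $\bar x\ne\bar y$. Since $w_j\to W$ and $\Lip W\le1$, the bound \eqref{confine} and the term $\chi$ force $d<2$ and $|\bar x|<2R$.

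The point $\bar x$ is not a contact point. This is clear outside the contact case. In the contact case, $u_j(\bar x)=h_j(\bar x)$ would give $w_j(\bar x)-w_j(\bar y)\le(|\pi|+o(1))d<(1-3\delta)d$, so that $\Phi(\bar x,\bar y)<0$.

As $|m(\bar x)\omega'(d)-1|\le C\delta$, we have $S\ge\gamma$ and $S\approx1+|q_j|$. Put $\ell=Rd^{1/4}$. From $\Phi(\bar x,\bar y)>0$ and \eqref{normalized} we get $\chi(\bar x)\le2Nd$, and hence
\[
|D^i\chi|\le Cd\,\ell^{-i}\quad\text{in }B_\ell(\bar x),\qquad i=0,1,2 .
\]
If $|\bar x|>5$, we replace $m$ by the constant $1+9\delta\ge m$, which keeps $(\bar x,\bar y)$ a maximum point. In either case $\tilde m(z)=m(\bar x+z)-m(\bar x)$ satisfies $|\tilde m|+|z||D\tilde m|\le C\delta\min\{|z|,1\}$.

\emph{Step 2: the map $T$.} Let $v\in\R^n$ with $|v|\le d/2$. For $|z|\le\ell$, maximality and Taylor's formula give
\[
a(z)-b(z+v)\le\psi(\bar x+z,\bar y+z+v)-\psi(\bar x,\bar y)\le-\xi\cdot v+C_1|v|^2/d+P_0(z),
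\]
where $P_0(z)=\tilde m(z)\omega(d)+d\,\tilde m(z)^2+\chi(\bar x+z)-\chi(\bar x)$. For all $z$, the gradient bound in \eqref{normalized} and $|\xi-q_j|\le2$ give
\[
a(z)-b(z+v)\le-\xi\cdot v+P_\infty(z),\qquad P_\infty(z)=C_1d\,(1+\eps_j|z|^\zeta).
\]
Put $P_1=\phi(\cdot/\ell)P_0+(1-\phi(\cdot/\ell))P_\infty$ and
\[
P=\phi(\cdot/r_1)P_1,\qquad E=(1-\phi(\cdot/r_1))|P_1|.
\]
Here $r_1=c_1\ell$ in the bounded case, with a small constant $c_1$, and $r_1=S^{1/\zeta}$ otherwise. Then
\begin{gather}
a(z)-b(z+v)\le-\xi\cdot v+C_1|v|^2/d+P(z)+E(z)\qquad(z\in\R^n,\ |v|\le d/2),\label{PE}\\
|P|+|z||DP|\le Cd\Big(\delta\min\{|z|,1\}+\min\{|z|/\ell,1\}\,(1+\eps_j|z|^\zeta)\Big),\label{Pbound}
\end{gather}
with $C$ independent of $c_1$. Thus $|P|\le Cd(\delta+c_1)$ in the bounded case, and $|P|\le Cd(1+\eps_jS)$ otherwise. In both cases we can arrange that $|P|\le dS\min\{1,\gamma/C_1\}/4$. Define
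\[
k=\tau\,\frac\xi S,\qquad\tau=\frac PS+\frac{4C_1P^2}{dS^3}.
\]
Then $|\tau|\le2|P|/S\le d/2$ and $-S\tau+C_1\tau^2/d+P\le0$. Taking $v=k(z)$ in \eqref{PE} gives $a\le b\circ T+E$. In the same way $\psi(\bar x+z,\bar y+Tz)\le\psi(\bar x,\bar y)$ for small $z$.

We also have $S|Dk|\le C|DP|\le Cd(\delta+1/\ell)$ in $\R^n$, and $S|D^2k|\le C(|D^2P|+|DP|^2/d)$. For large $R$, we have $P=P_0$ and $E=0$ in $B_{d/4}$. So Lemma~\ref{lem:coupling} applies, with
\[
\mu=Cd(\delta+1/\ell)=C\big(\delta d+d^{3/4}/R\big).
\]

\emph{Step 3: the error terms.} We use $H\le|a|\le CS|z|(1+|z|^\zeta)$, the bound \eqref{Pbound}, and $\min\{t,1\}\le t^{2\beta}$. Since $2\beta+\zeta p=3\beta<\kappa$,
\[
I_1\le CS^{p-2}d\,(\delta+\ell^{-2\beta})\int_{d/8}^\infty r^{2\beta-1-\kappa}(1+r^\zeta)^p\dd r\le CS^{p-2}(\delta+R^{-2\beta})\,d^{1+3\beta/2-\kappa}.
\]
The term $\mu S^{p-2}d^{1-\kappa}$ obeys the same bound.

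The function $E$ is supported in $|z|\ge r_1/2$. There $E\le Cd(1+|z|^\zeta)$ and $|b\circ T|+E\le C|z|(1+|z|^\zeta)$; in the unbounded case this uses $S\le C|z|^\zeta$. Recall that $\sigma=\kappa$ if $p\ge2$ and $\sigma=sp$ if $p\le2$. The bounds following \eqref{J} give
\[
I_2\le Cd^{1-\kappa}(d/r_1)^\sigma(1+r_1^\zeta)^{p-1}.
\]
In the bounded case this is at most $CR^{-\sigma+\zeta(p-1)}d^{1-\kappa+3\sigma/4}\le CR^{-2\beta}d^{1+\beta-\kappa}$. In the other case it is at most $CS^{p-1-\sigma/\zeta}d^{1-\kappa+\sigma}=o(1)S^{p-2}d^{1+\beta-\kappa}$ as $j\to\infty$. Finally, $|f_j(\bar x)-f_j(\bar y)|\le C\eps_jS^{p-2}d^{1+\beta-\kappa}$.

Take $R$ with $R^{-2\beta}\le\delta^2$, and then $j$ large. Inequality \eqref{coupling} becomes
\begin{equation}\label{key}
S^{2-p}\int GK_j\dd z+\delta\,d^{1+\beta-\kappa}\mathbf 1_{\{d\le1/2\}}\le C\delta\,(d^{\beta/2}+\delta)\,d^{1+\beta-\kappa}.
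\end{equation}
Both sides are of first order in $\delta$. For small $\delta$ we conclude that $d\ge d_0$, with $d_0>0$ \emph{independent of $\delta$}, and that $S^{2-p}\int GK_j\le C\delta$. By \eqref{confine} and $d\ge d_0$, we also have $|\bar x|<2$ for large $j$.

\emph{Step 4: passage to the limit.} Let $\delta\to0$, with $R,j\to\infty$ chosen as above. Along a subsequence $(\bar x,\bar y)\to(x_*,y_*)$ with $x_*\ne y_*$, and
\[
W(x_*)-W(y_*)=|x_*-y_*| .
\]
Since $\ell,r_1\to\infty$, both $Sk$ and $E$ tend to zero locally uniformly. Hence $b\circ T+E-a$ converges to
\[
D_*(z)=\Delta_zW(y_*)-\Delta_zW(x_*)\ge0 .
\]
By \eqref{J}, $\liminf S^{2-p}G(z)>0$ for a.e. $z$ with $D_*(z)>0$. In the bounded case this is immediate. Otherwise it holds because $a(z)/S$ and $b(Tz)/S$ converge to the same nonzero linear function. Fatou's lemma gives $D_*\equiv0$, that is,
\[
W(x+x_*-y_*)-W(x)=|x_*-y_*|\qquad\text{for all }x .
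\]
As $\Lip W\le1$, it follows that $\nabla W=(x_*-y_*)/|x_*-y_*|$ a.e.
\end{proof}

\subsection{A Liouville theorem in one dimension}

Let $V:\R\to\R$ be Lipschitz, and let $K_1$ be an even measurable kernel with $K_1(t)\approx|t|^{-1-sp}$. For a compactly supported Lipschitz function $\varphi$, set
\[
\mathcal I_\varphi(t)=\int_\R\varphi\,\big[J(\Delta_tV)+J(\Delta_{-t}V)\big]\dd x=-\int_\R J(\Delta_tV)\,\Delta_t\varphi\dd x .
\]
For $\kappa\le1$, the operator may be undefined on functions of linear growth, but differences of its values are defined. We thus use the condition
\begin{equation}\label{oneD}
\int_0^\infty\big(\mathcal I_{\varphi_1}-\mathcal I_{\varphi_2}\big)K_1\dd t\le0\qquad\text{whenever }\varphi_i\ge0,\ \int\varphi_i=1,\ \operatorname{supp}\varphi_2\subset(-\infty,0).
\end{equation}
It says that, up to one additive constant, $V$ is a supersolution in $\R$ and a solution in $(-\infty,0)$. The integral converges absolutely. Indeed, $\mathcal I_{\varphi_1}-\mathcal I_{\varphi_2}$ is $O(t^p)$ near zero and $O(t^{(p-2)_+})$ at infinity.

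\begin{lemma}\label{lem:oneD}
Let $0\le V'\le1$, let $V(x)=x$ for $x\ge0$, and assume \eqref{oneD}. If $\kappa\ge1$, then $V(x)=x+o(|x|)$ as $x\to-\infty$. If $\kappa<1$, then $V'\ge\mu$ a.e. for some $\mu>0$.
\end{lemma}

\begin{proof}
\emph{The case $\kappa\ge1$.} The function $w(x)=V(x)-x$ is nonnegative and nonincreasing. Fix $\varphi_1$ supported in $(0,1)$, and let $\varphi_2(x)=R^{-1}\varphi_1(x/R+2)$ with $R>1$. For $t\le R$ we have $|\mathcal I_{\varphi_2}(t)|\le Ct^p/R$. For $t>R$, the difference $|\mathcal I_{\varphi_1}-\mathcal I_{\varphi_2}|$ is at most $CRt^{p-2}$ if $p\ge2$, and at most $CR^{p-1}$ if $p<2$. So \eqref{oneD} gives $\int_0^R\mathcal I_{\varphi_1}K_1\le CR^{1-\kappa}$. On the other hand,
\[
\mathcal I_{\varphi_1}(t)=\int\varphi_1(x)\big[J(t)-J(t-w(x-t))\big]\dd x\ge c\,w(1-t)\,t^{p-2}.
\]
Therefore $\int_1^Rw(1-t)\,t^{-1-\kappa}\dd t\le CR^{1-\kappa}$. Let $R\to\infty$. If $\kappa>1$, we get $w\equiv0$. If $\kappa=1$, the integral converges at infinity, and the monotonicity of $w$ gives $w(-t)=o(t)$.

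\emph{The case $\kappa<1$.} Now $|t|^{p-1}K_1$ is integrable near zero. Thus
\[
\mathcal D(x,y)=\int_\R\big[J(\Delta_tV(y))-J(\Delta_tV(x))\big]K_1(t)\dd t
\]
converges absolutely and is continuous. By \eqref{oneD}, $\mathcal D(x,y)\le0$ for all $x<0$ and $y\in\R$.

Let $\eps=-V(-1)$, $x=-\frac34$ and $y=-\frac14$. Then $\Delta_tV(y)-\Delta_tV(x)$ is at least $-\eps$ for all $t$, and at least $\frac12-\eps$ for $t\in[1,2]$. The negative part of the integrand of $\mathcal D(x,y)$ is bounded by
\[
C\min\big\{|t|^{p-1},\ \eps^{\min\{1,p-1\}}(1+|t|)^{(p-2)_+}\big\}K_1(t),
\]
whose integral tends to $0$ with $\eps$. The interval $[1,2]$ contributes at least $c$ when $\eps\le\frac14$. Hence $\eps\ge\eps_0$, for some $\eps_0\in(0,1)$ that depends only on $s$, $p$ and the bounds for $K_1$. The hypotheses are invariant under $V\mapsto V(R\,\cdot)/R$, so
\begin{equation}\label{macro}
V(x)\le\eps_0x\qquad(x\le0).
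\end{equation}

To bound $V'$ from below we use a cutoff in the \emph{values} of $V$. Let $g(r)=\min\{(r+2)_+,1\}$, and for $\tau\in(0,1]$ and $\mu\in(0,\frac12]$ set
\[
\Theta(x)=V(x+\tau)-V(x)-\mu\tau\,g(V(x)).
\]
Suppose that $\Theta$ is negative somewhere. It is nonnegative where $x\ge0$ or $V(x)\le-2$. By \eqref{macro}, it has a negative minimum at some $x\in[-2/\eps_0,0)$. Put $y=x+\tau$, $a=\Delta_tV(x)$ and $b=\Delta_tV(y)$. Minimality gives $b\ge a-\mu\tau\min\{|a|,1\}$. Using \eqref{J} and $|a|\le|t|$, we get
\[
J(b)-J(a)\ge-C\mu\tau\min\{|a|^{p-1},|a|^{p-2}\}\ge-C\mu\tau\min\big\{|t|^{p-1},(1+|t|)^{(p-2)_+}\big\}.
\]
Let $L=1+2/\eps_0$. For $t\in[L,2L]$ we have $1\le a\le2L$ and $b-a=\tau-(V(y)-V(x))\ge\tau/2$, so that $J(b)-J(a)\ge c\tau$. Altogether $\mathcal D(x,y)\ge(c-C\mu)\tau$, which is impossible for small $\mu$.

Thus $\Theta\ge0$ for every $\tau\in(0,1]$, and $V'\ge\mu$ a.e. in $(-1,\infty)$. By scaling, the same bound holds a.e. in $\R$.
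\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
If the proposition fails, there is a normalized sequence such that
\begin{equation}\label{bad}
\inf_{q'\in\R^n}\|\nabla u_j-q'\|_{L^\infty(B_1)}\ge\tfrac12\qquad\text{for all }j .
\end{equation}

\emph{Step 1: no blow-down of $W$ is affine.} First, $W$ itself is not affine. Otherwise let $\nu=\nabla W$, which equals $\pi$ in the contact case. Choose $M\in(0,\frac12)$, with $M\neq|q+\nu|$ in the bounded case. Lemma~\ref{lem:extremal} gives $0=|\nabla W-\nu|=M$, which is absurd.

Next, let $R_i\to\infty$ and suppose that $(W(R_ix)-W(0))/R_i$ converges to $W_\infty$. If $j_i\to\infty$ fast enough, then by \eqref{scaling} the functions $u_{j_i}(R_ix)/R_i$ form a normalized sequence with limit $W_\infty$. It falls into the same cases as the original sequence, with the same $q$ and $\pi$, and it satisfies \eqref{bad}. Hence $W_\infty$ is not affine.

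\emph{Step 2: the extremal slopes.} Let $M(\nu)=\Lip(W-\nu\cdot x)$, which is positive for every $\nu$ by Step 1. In the construction above, lower semicontinuity lets us choose $j_i$ so large that also
\[
\liminf_{i\to\infty}\|\nabla w_{j_i}-\nu\|_{L^\infty(B_{R_i})}\ge M(\nu).
\]
We have $\Lip(W_\infty-\nu\cdot x)\le M(\nu)$, and $W_\infty$ is not affine. So one of the last two assumptions of Lemma~\ref{lem:extremal} must fail. For every $\nu\in\R^n$, therefore,
\[
M(\nu)=|q+\nu|\ \text{ (bounded case)}\qquad\text{or}\qquad M(\nu)=|\pi-\nu|\ \text{ (contact case)}.
\]
If only one option were available, the choice $\nu=-q$ or $\nu=\pi$ would give $M(\nu)=0$. Hence we are in both the bounded case and the contact case. Put $U=W+q\cdot x=\lim(u_j-u_j(0))$ and $\bar\pi=q+\pi$. Then
\begin{equation}\label{twoslopes}
0<\Lip(U-\nu\cdot x)\in\{|\nu|,\,|\nu-\bar\pi|\}\qquad\text{for every }\nu\in\R^n .
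\end{equation}

\emph{Step 3: reduction to one dimension.} Taking $\nu=0$ in \eqref{twoslopes} shows that $\bar\pi\ne0$. Taking $\nu=\bar\pi/2+v$ with $v\perp\bar\pi$ gives
\[
|\nabla U|^2\le\bar\pi\cdot\nabla U+2v\cdot\nabla U\qquad\text{a.e.}
\]
As $v$ is arbitrary, $\nabla U$ lies a.e. on the segment $[0,\bar\pi]$. Thus $U(x)=|\bar\pi|V(x\cdot e)$, where $e=\bar\pi/|\bar\pi|$ and $0\le V'\le1$. The choice $\nu=\bar\pi$ in \eqref{twoslopes} gives
\begin{equation}\label{infzero}
\operatorname*{ess\,inf}V'=0 .
\end{equation}
The limit obstacle corresponds to a line of slope $1$ that touches $V$ from below. Since $V'\le1$ and $V$ is not affine, the two coincide exactly on a half-line. After a translation and the addition of a constant, $V(t)=t$ for $t\ge0$ and $V(t)>t$ for $t<0$. In particular $u_j>h_j$ on any compact subset of $\{x\cdot e<0\}$, for large $j$.

Let $\varphi_1,\varphi_2$ be as in \eqref{oneD}, and let $\varphi_0\ge0$ be a test function of unit mass on $e^\perp$. The function $\eta(te+x')=(\varphi_1-\varphi_2)(t)\varphi_0(x')$ has mean zero. Hence, with $\cL_j$ the operator with kernel $K_j$,
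\[
\langle\cL_ju_j,\eta\rangle\ge\int f_j\eta\dd x\to0 .
\]
The inner integral $\int J(\Delta_zu_j)\Delta_z\eta\dd x$ is bounded by $C|z|^p$ for $|z|\le1$. For $|z|>1$ it is bounded by $C|z|^{(p-2)_++\zeta(p-1)}$, because $\int\eta=0$ and $|\Delta_zu_j(x)-\Delta_zu_j(0)|\le C|z|^\zeta$ on the support of $\eta$. Since $\zeta(p-1)<\sigma$, dominated convergence in $z$ applies. It yields \eqref{oneD}, with $K_1(t)=\int_{e^\perp}K(te+z')\dd z'$.

We can now apply Lemma~\ref{lem:oneD}. If $\kappa\ge1$, every blow-down of $W$ is affine, contrary to Step 1. If $\kappa<1$, we contradict \eqref{infzero}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By homogeneity, assume that $\|u\|_{L^\infty(B_2)}$, $\Tail(u;2)$, $[f]_\theta$ and the relevant norm of $h$ are at most $1$. By Theorem~\ref{thm:lip}, $u$ is Lipschitz in $B_1$. Take $\eta\in C_0^\infty(B_1)$ with $0\le\eta\le1$ and $\eta=1$ in $B_{7/8}$. Then $\eta u$ is bounded and Lipschitz in $\R^n$. It solves \eqref{problem} in $B_{3/4}$, with $f$ replaced by
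\[
f(x)+\int_{|y|\ge7/8}\big[J(u(x)-\eta(y)u(y))-J(u(x)-u(y))\big]K(x-y)\dd y .
\]
The integral is H\"older continuous in $B_{3/4}$ with exponent $\min\{1,p-1\}\ge\theta$. So we may assume that $u$ is bounded, that $|\nabla u|\le C$ in $\R^n$, and that $u$ solves \eqref{problem} in $B_{3/4}$ with $[f]_\theta\le C$.

Fix $x_0\in B_{1/2}$, and let $\eps$ be as in Proposition~\ref{prop:decay}. Set
\[
\lambda=(\eps/10)^{1/\zeta},\qquad r_i=\frac\eps4\lambda^i,\qquad\alpha_1=\frac{\theta+\kappa-1}{\max\{1,p-1\}} .
\]
For a large constant $m_0$, define
\[
m_{i+1}=\max\Big\{\frac{m_i}2,\ \ \eps^{-1}\osc_{B_{r_{i+1}/\eps}(x_0)}\nabla h,\ \ m_0r_{i+1}^{\alpha_1}\Big\}.
\]
Then $m_i\le m_0$ for all $i$. We claim that there are vectors $q_i$ such that
\begin{equation}\label{induction}
|\nabla u(x)-q_i|\le m_i\Big(1+\eps\big(|x-x_0|/r_i\big)^\zeta\Big)\qquad\text{a.e. in }\R^n .
\end{equation}
For $i=0$ take $q_0=0$. Assume \eqref{induction} for some $i$, so that $|q_i|\le3m_0$. We apply Proposition~\ref{prop:decay} to $u(x_0+r_ix)/(r_im_i)$, with slope $q_i/m_i$. By \eqref{scaling}, the condition on the right-hand side reads
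\[
r_i^{\theta+\kappa-1}[f]_\theta\le\eps\,m_i(m_i+|q_i|)^{p-2}.
\]
Since $m_0r_i^{\alpha_1}\le m_i\le m_0$, the right-hand side is at least $c\,\eps\,m_0^{p-1}r_i^{\theta+\kappa-1}$, both for $p\ge2$ and for $p<2$. So the condition holds when $m_0$ is large.

We obtain $q_{i+1}$ with $|\nabla u-q_{i+1}|\le m_i/2\le m_{i+1}$ in $B_{r_i}(x_0)$. In particular $|q_{i+1}-q_i|\le3m_i$. Outside that ball we have $t=(|x-x_0|/r_i)^\zeta\ge1$, and
\[
|\nabla u-q_{i+1}|\le m_i(4+\eps t)\le5m_it\le m_{i+1}\,\eps\lambda^{-\zeta}t .
\]
This proves \eqref{induction} for $i+1$.

It follows that the essential oscillation of $\nabla u$ in $B_{r_i}(x_0)$ is at most $4m_i$. If $h\in C^1(\overline B_2)$, then $m_i\to0$ uniformly in $x_0$, and so $u\in C^1(B_{1/2})$. Finally, choose $\alpha_0\in(0,1)$ with $\alpha_0\le\alpha_1$ and $\lambda^{\alpha_0}\ge\frac12$. If $h\in C^{1,\alpha}$ with $\alpha\le\alpha_0$, then $m_i\le Cr_i^\alpha$, which gives the estimate.
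\end{proof}

\section{Sharpness}\label{sec_sharp}

In this section $K(z)=|z|^{-n-sp}$ and $h\equiv0$, so the obstacle has zero gradient at every free boundary point. We allow $\kappa\le0$. It suffices to work with $n=1$. Indeed, integrating out the remaining variables shows that a solution in $(-1,1)$, viewed as a function of $x_1$, is a solution in $\{|x_1|<1\}\subset\R^n$, with $f$ multiplied by a positive constant.

\begin{theorem}\label{thm:range}
Let $p\ge2$. There are a bounded solution $u$ to \eqref{problem} in $(-1,1)$ with $h\equiv f\equiv0$, and a point $x_0\in(-1,1)$, such that $u=0$ in $(-1,x_0]$ and
\[
\limsup_{r\downarrow0}\frac{u(x_0+r)}{r^\gamma}>0\qquad\text{for}\quad
\begin{cases}
\gamma=1&\text{if }p>2/(1-s),\\
\text{every }\gamma>1&\text{if }p=2/(1-s),\\
\gamma=1+\kappa/(p-1)&\text{if }p<2/(1-s).
\end{cases}
\]
\end{theorem}

\begin{proof}
Let $g$ be continuous and piecewise linear, with nodes $-3,-2,0,1$, equal to $-A$ in $(-\infty,-3]$, to $0$ in $[-2,0]$, and to $1$ in $[1,\infty)$. Let $u$ be the variational solution of \cite{KKP} in $(-1,1)$ with exterior datum $g$. Testing with $\min\{u,1\}$ shows that $u\le1$. Testing the problems for $u$ and for $u(\cdot+\tau)$, $\tau>0$, with the minimum and the maximum of these two functions shows that $u$ is nondecreasing.

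If $u$ vanished in $(-1,1)$, then $\cL u(x)\to-\infty$ as $x\uparrow1$, which is impossible for a supersolution. If $u$ were positive in $(-1,1)$, Lemma~\ref{lem:pointwise} at a maximum point of $u(x)-8x^2$ would give $0\le C-cA^{p-1}$, which is false for large $A$. Fix such an $A$. Then $\{u>0\}\cap(-1,1)=(x_0,1)$ for some $x_0\in(-1,1)$.

In all three cases $\gamma\ge1$, $\gamma(p-1)\ge sp+1$ and $\gamma(p-2)\ne sp$. Suppose that $u(x_0+r)=o(r^\gamma)$, and let $M=u(x_0+7r)=o(r^\gamma)$. Let $x$ maximize $u-2M(\cdot-x_0-2r)^2/r^2$ over $x_0+[0,4r]$, and let $y$ minimize $u+2M(\cdot-x_0-5r)^2/r^2$ over $x_0+[3r,7r]$. Then $x-x_0\in(r,3r)$ and $y-x_0\in(4r,6r)$. Put $a(t)=\Delta_tu(x)$ and $b(t)=\Delta_tu(y)$. Lemma~\ref{lem:pointwise}, with the touching parabolas used for $|t|<r$, gives
\begin{equation}\label{ex1}
\int_{|t|>r}\big[J(b)-J(a)\big]K\dd t\le CM^{p-1}r^{-sp}=o(r).
\end{equation}
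We have $b\ge a-M+D$, where $D(t)=u(y+t)-u(x+t)\ge0$. For $|t|>r$ we also have $|a|+M\le C\min\{|t|^\gamma,1\}$. Hence
\[
\int_{|t|>r}\big[J(a)-J(a-M)\big]K\dd t\le CM\big(1+r^{\gamma(p-2)-sp}\big)=o(r).
\]
On the other hand, $J(a-M+D)-J(a-M)$ is nonnegative for all $t$. It is at least $cr$ when $x+t\in(-3,-\frac52)$, since there $D\ge Ar$ and $a\le-A/2$. So the left-hand side of \eqref{ex1} is at least $cr-o(r)$, a contradiction.
\end{proof}

For $p>3$ we have $\kappa/(p-1)<\kappa/2$, so this example is not $C^{1,\kappa/2}$. With a $C^1$ right-hand side, the same failure occurs for every $p>2$. For $0\le\alpha<\kappa/(p-1)$ define
\[
\mathcal E(\alpha)=\pv\int_\R Q_\alpha(t)^{p-2}\,\frac{1-t^\alpha\mathbf 1_{\{t>0\}}}{|1-t|^{1+\kappa}}\dd t,\qquad Q_\alpha(t)=\frac{1-t_+^{1+\alpha}}{1-t}.
\]

\begin{theorem}\label{thm:drop}
Let $2<p<2/(1-s)$. Then $\mathcal E$ has a zero $\beta_*$ with
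\[
\max\Big\{0,\frac{\kappa-1}{p-1}\Big\}<\beta_*<\min\Big\{\frac\kappa2,\frac\kappa{p-1}\Big\},
\]
and $u(x)=\min\{x_+,2\}^{1+\beta_*}$ solves \eqref{problem} in $(-1,1)$ with $h\equiv0$ and some $f\in C^1([-1,1])$. In particular, $\alpha_0\le\beta_*$ in Theorem~\ref{thm:main}.
\end{theorem}

\begin{proof}
Let $\alpha\ge0$ be such that $\nu=\alpha(p-1)+1-\kappa$ lies in $(0,1)$. Put $V(x)=x_+^{1+\alpha}$ and, for $x\ne0$,
\[
F(x)=\pv\int_\R\Big[J(V(x)-V(y))K(x-y)+J(V(y))K(y)\Big]\dd y .
\]
The integral converges at $y=0$ because $\nu>0$, and at infinity because $\nu<1$. The function $F$ is homogeneous of degree $\nu$. For $x<0$ it is positive, since $K(y)>K(x-y)$ when $y>0$. For $x>0$ we have $F(x)=C_\alpha x^\nu$, where $C_\alpha$ is continuous in $\alpha$. Differentiating at $x=1$, after the substitution $y=x+z$ in the first term, gives
\[
\nu\,C_\alpha=(p-1)(1+\alpha)\,\mathcal E(\alpha).
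\]

We check that $C_\alpha$ is positive near the left end of the stated interval. If $\kappa<1$, this follows from $\mathcal E(0)>0$. If $\kappa\ge1$, then $\nu\downarrow0$ at that end. The term $\int_0^1J(V)K=1/\nu$ then tends to $+\infty$, while the rest of the integral stays bounded.

Next, $C_\alpha$ is negative near the right end. If $p\ge3$, the contribution of large $t$ makes $\mathcal E(\alpha)\to-\infty$ as $\alpha\uparrow\kappa/(p-1)$. If $p<3$, we use the classical fact that $t_+^{\kappa/2}$ is $\frac\kappa2$-harmonic in $(0,\infty)$. It gives
\[
\mathcal E(\kappa/2)=\int_\R\big(Q_{\kappa/2}(t)^{p-2}-Q_{\kappa/2}(1)^{p-2}\big)\frac{1-t_+^{\kappa/2}}{|1-t|^{1+\kappa}}\dd t .
\]
This is negative, because $Q_{\kappa/2}$ is strictly increasing and $p>2$. Hence $C_{\beta_*}=0$ for some $\beta_*$ in the stated interval.

Take $\alpha=\beta_*$. For $0<|x|<1$ we have $\cL u=F+f$, where
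\[
f(x)=-\int_0^2J(V)K\dd y+\int_2^\infty\Big[\big(J(V(x)-V(2))-J(V(x)-V(y))\big)K(x-y)-J(V(y))K(y)\Big]\dd y .
\]
Since $V\in C^1$ and $p>2$, we have $f\in C^1([-1,1])$. For cutoffs $\eta_\eps$ at scale $\eps$ around the origin, $|\langle\cL u,\eta_\eps\rangle|\le C\eps$. So the identity $\cL u=F+f$ holds weakly in all of $(-1,1)$. As $F\ge0$, with $F=0$ for $x>0$, the function $u$ solves \eqref{problem}.
\end{proof}

\end{document}
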